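# Uniform homogenization of line and surface tension energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study energies of $m$-dimensional currents in $\mathbb R^n$ with multiplicities in a lattice, such as the line tension of dislocations and the area of integral currents. We prove that, as the lattice is refined, the least energy with a prescribed boundary converges to the least homogenized energy, with a relative error that tends to zero uniformly over all boundaries. In particular, the least area bounded by $p$ times an integral cycle is at most $(1+\varepsilon)p$ times its real filling volume as soon as $p\ge p_0(\varepsilon,n)$. Federer's theorem of 1974 gives this with $p_0$ depending on the cycle.

**Keywords.** Homogenization, dislocations, currents, Plateau problem, filling volume.

## 1. Introduction

This paper concerns the homogenization of energies of the form
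$$\int_\Gamma\psi(\theta,\xi)\,d\mathcal H^m,\tag{1.1}$$
defined on currents $U=\theta\otimes\xi\,\mathcal H^m\llcorner\Gamma$. Here $\Gamma\subset\mathbb R^n$ is $m$-rectifiable, $\xi$ is its orientation, and the multiplicity $\theta$ takes values in $\mathbb Z^N$. For $m=1$ and $n=3$, $\theta$ is the Burgers vector of a dislocation and $\psi$ is its line tension. For $N=1$ and $\psi=|\theta|$, (1.1) is the area of an integral current.

When the lattice is replaced by $\sigma\mathbb Z^N$, the energy becomes
$$E_\sigma(U)=\int_\Gamma\sigma\,\psi\Big(\frac\theta\sigma,\xi\Big)\,d\mathcal H^m.\tag{1.2}$$
For closed lines in dimension three, Fortuna and Garroni [7] showed that $E_\sigma$ $\Gamma$-converges, as $\sigma\to0$, to
$$E_0(S)=\int g\Big(\frac{dS}{d\|S\|}\Big)\,d\|S\|,\tag{1.3}$$
where $g$ is convex and $1$-homogeneous. The planar case is due to Conti, Garroni and Müller [4].

These theorems fix the limit configuration first, and how small $\sigma$ must be depends on its finest detail. We remove this dependence for problems with a prescribed boundary. Given $T$ with multiplicities in $\mathbb Z^N$, let $\mathcal E_\sigma(T)$ and $\mathcal E_0(T)$ be the infima of $E_\sigma$ and $E_0$ among currents with boundary $T$. Our main result, Theorem 2.1, is that
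$$\lim_{p\to\infty}\ \sup_{T\ne0}\ \frac{\mathcal E_{1/p}(T)}{\mathcal E_0(T)}=1\tag{1.4}$$
in every dimension and codimension. Nothing is assumed about the mass of $T$, the number of its components, or the number of length scales it contains.

For the area, the problem has a long history. Let $\mathrm{FV}$ and $\mathrm{FV}_{\mathbb R}$ denote the integral and the real filling volume. L. C. Young [15] found a curve in $\mathbb R^4$ with $\mathrm{FV}(2T)<2\,\mathrm{FV}(T)$. Federer [6] proved that $\mathrm{FV}(pT)/p\to\mathrm{FV}_{\mathbb R}(T)$ for each fixed $T$. Morgan [8] and White [13] showed that no single $p$ gives equality for all curves. R. Young [16] proved that $\mathrm{FV}(T)\le c_p\,\mathrm{FV}(pT)$, and left open the behaviour for large $p$.

By (1.4), Federer's limit is uniform in $T$. As a first step we show that the ratio in (1.4) is bounded (Proposition 3.3). Most of the work goes into replacing that bound by $1+\varepsilon$. To our knowledge, (1.4) is new also for lines with vector multiplicities, where boundedness is elementary.

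The difficulty lies in the upper bound. A real minimizer may spread its mass over arbitrarily many scales, with a density far below $1/p$ at each of them. For example, many light sheets may run alongside a heavy one at distances $2^{-1},2^{-2},\dots$ Rounding these parts one scale at a time costs a fixed fraction of the energy.

We split such parts into blocks, keep each block with a small probability, and amplify those that are kept. This preserves the energy on average, but it changes the boundary. For all but a controlled family of blocks, the change can be undone by modifying the multiplicity of a nearby flat sheet. The modifications are independent and live on the same current, so they add up in $L^2$, and their sum is small.

Several tools are adapted from other work. Removing the smallest offending cube and closing the cut follows Arora [1] and R. Young [16]. Telescoping along slices is inspired by Cheeger, Kleiner and Naor [2] and by Orponen [9]. Lemma 4.3 is a weak geometric lemma in the sense of David and Semmes [5], stated in terms close to Tolsa's $\alpha$-numbers [12]; its use of cancellation between scales resembles [11]. Sampling with amplification is familiar from graph sparsification [10]. Apart from standard geometric measure theory, the only result used without proof is R. Young's theorem on cycles modulo $2$.

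Section 2 contains the definitions, the main theorem and the lower bound. Section 3 gives two basic approximation results. Section 4 develops the multiscale construction for cycles, and Section 5 proves the upper bound.

## 2. Preliminaries and statement of the main result

We fix $1\le m<n$ and $N\ge1$, and set $k=n-m$. We write $Q(x,r)=x+(-r,r)^n$ and call $r$ the radius of this cube. A number is *dyadic* if it is an integer power of $2$.

The letter $C$ denotes constants depending only on $n$, $N$ and $\psi$. The letter $K$ denotes constants that may also depend on $\varepsilon$ and on the parameters of the statement being proved.

### 2.1. Configurations

Unless stated otherwise, a *current* is an $N$-tuple $X=(X^1,\dots,X^N)$ of $m$-currents in $\mathbb R^n$ with compact support and finite mass. It is thus a measure with values in $\mathbb R^N\otimes\Lambda_m\mathbb R^n$. Its total variation for the Euclidean norm is $\|X\|$, and $\mathbf M(X)=\|X\|(\mathbb R^n)$. We write $X_I$ for the coefficient of the coordinate $m$-vector $e_I$.

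A current is *normal* if $\mathbf M(\partial X)<\infty$, and a *cycle* if $\partial X=0$. It is *polyhedral* if it is a finite sum of oriented convex polytopes with constant multiplicities. We denote by $\mathbf I_\sigma$ the normal currents $\theta\otimes\xi\,\mathcal H^m\llcorner\Gamma$ with $\Gamma$ rectifiable and $\theta\in\sigma\mathbb Z^N$. *Integer* means that the multiplicities lie in $\mathbb Z^N$.

Errors will be measured by the seminorm
$$\mathbf B(X)=\inf\{\mathbf M(W):\partial W=\partial X\}\le\mathbf M(X).$$
Let $\varphi$ be an even mollifier supported in $Q(0,1)$, and let $\varphi_s=s^{-n}\varphi(\cdot/s)$. The homotopy formula gives
$$\mathbf B(X-X*\varphi_s)\le Cs\,\mathbf M(\partial X).\tag{2.1}$$
Suppose that $V$ has locally finite mass, $\partial V=0$, and $w$ is Lipschitz with compact support. Applying (2.1) to $wV$ and commuting $w$ with the convolution, we get
$$\mathbf B(wV)\le\int|w|\,|V*\varphi_s|\,dx+Cs\operatorname{Lip}(w)\,\|V\|\big(\operatorname{spt}\nabla w+\overline{Q(0,s)}\big).\tag{2.2}$$
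The same holds for $w\otimes V$ when $V$ is scalar and $w$ takes values in $\mathbb R^N$.

### 2.2. Energy densities

The density $\psi(b,\xi)$ is a Borel function of $b\in\mathbb Z^N$ and of the unit simple $m$-vector $\xi$. We assume that $\psi(-b,-\xi)=\psi(b,\xi)$ and that, for some $c\ge1$,
$$c^{-1}|b|\le\psi(b,\xi)\le c|b|,\qquad \psi(b+b',\xi)\le\psi(b,\xi)+\psi(b',\xi).$$
The $\mathcal H^1$-elliptic densities of [7] have these properties by [3, Lemma 3.2]. The energy $E_\sigma$ is subadditive on $\mathbf I_\sigma$, and $E_\sigma\le c\,\mathbf M$.

The homogenized density is
$$g(\Xi)=\inf\Big\{\sum_i\lambda_i\psi(b_i,\xi_i):\ \Xi=\sum_i\lambda_i\,b_i\otimes\xi_i,\ \lambda_i\ge0\Big\},$$
where the sums are finite. It is convex and positively $1$-homogeneous, and $c^{-1}|\Xi|\le g(\Xi)\le C|\Xi|$. In the setting of [7] it is the density found there. We will often use that $E_0(wX)$ is additive in the weight $w\ge0$, and that $|E_0(X)-E_0(X')|\le C\,\mathbf M(X-X')$.

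### 2.3. The uniform homogenization result

For $T\in\partial\mathbf I_1$ and $\sigma=1/p$ with $p\in\mathbb N$, set
$$\mathcal E_\sigma(T)=\inf\{E_\sigma(U):U\in\mathbf I_\sigma,\ \partial U=T\},\qquad \mathcal E_0(T)=\inf\{E_0(S):\partial S=T\}.$$

**Theorem 2.1.** *For every $\varepsilon>0$ there is $p_0=p_0(\varepsilon,n,N,\psi)$ such that*
$$\mathcal E_0(T)\le\mathcal E_{1/p}(T)\le(1+\varepsilon)\,\mathcal E_0(T)$$
*for all integers $p\ge p_0$ and all $T\in\partial\mathbf I_1$.*

For $N=1$ and $\psi=|b|$, the function $g$ is the usual mass norm on $m$-vectors, and $\mathcal E_{1/p}(T)=\mathrm{FV}(pT)/p$. This gives the following case.

**Corollary 2.2.** *For every $\varepsilon>0$ there is $p_0(\varepsilon,n)$ such that, for all $p\ge p_0$, the boundary $T$ of any integral $m$-current in $\mathbb R^n$ satisfies*
$$p\,\mathrm{FV}_{\mathbb R}(T)\le\mathrm{FV}(pT)\le(1+\varepsilon)\,p\,\mathrm{FV}_{\mathbb R}(T).$$
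*In particular, $\mathrm{FV}(qpT)\ge q\,\mathrm{FV}(pT)/(1+\varepsilon)$ for every $q\in\mathbb N$.*

**Remark 2.3.** By [8, 13], $\varepsilon$ cannot be taken equal to $0$ for any $p$. Our proof uses a compactness argument and gives no explicit $p_0$. Theorem 2.1 also shows that the homogenized problem has almost minimizers carried by sets of $\mathcal H^m$-measure at most $K\mathcal E_0(T)$.

The lower bound in Theorem 2.1 is immediate. Indeed $g(\theta\otimes\xi)\le\sigma\psi(\theta/\sigma,\xi)$ for $\theta\in\sigma\mathbb Z^N$, so $E_0\le E_\sigma$ on $\mathbf I_\sigma$. The rest of the paper proves the upper bound.

## 3. Approximation by quantized currents

### 3.1. Rounding up to a constant factor

We use the deformation theorem in the averaged form of White [14], constructed one coordinate at a time.

Fix a grid $x+s\mathbb Z^n$, and cut a normal current $X$, of any dimension, along the grid hyperplanes orthogonal to $e_i$. Let $H_iX$ be the current swept out by moving each part, parallel to $e_i$, from the middle hyperplane of its slab to its actual position. Put $P_iX=X-\partial H_iX-H_i\partial X$. By the homotopy formula, $P_iX$ consists of the projected parts and of the slices of $X$ multiplied by segments of length $s$.

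Set $P=P_n\cdots P_1$ and $H=\sum_iH_iP_{i-1}\cdots P_1$. For almost every $x$,
$$X=PX+\partial HX+H\partial X,\qquad \partial P=P\partial,\qquad PX=\sum_\Delta(X\cdot\Delta)\,\Delta^*.\tag{3.1}$$
Here $\Delta$ runs over the cubes of the grid whose dimension is complementary to that of $X$, $X\cdot\Delta$ is the intersection number, and $\Delta^*$ is the dual cube. Both operators are linear, and they preserve polyhedral currents and integer currents. By the slicing inequality, the averages over $x$ satisfy
$$\mathbb E\,\mathbf M(PX)\le C\,\mathbf M(X),\qquad\mathbb E\,\mathbf M(HX)\le Cs\,\mathbf M(X).$$

Let $\Phi(t)=1-e^{-t}$. The next lemma will be used twice.

**Lemma 3.1.** *Let $\mathcal V$ be the set of vertices of a $k$-dimensional cube in $\mathbb R^n$. Suppose that the functions $v_j\ge0$, $j\in\mathbb Z$, satisfy*
$$v_{j+1}(x)\le\sum_{a\in\mathcal V}v_j(x+2^ja)\quad\text{a.e.},\qquad 2^{-jk}\int v_j\,dx\le M.$$
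*Then*
$$\sum_j2^{-jk}\int\max_{a\ne a'}\Phi\big(v_j(x+2^ja)\big)\,\Phi\big(v_j(x+2^ja')\big)\,dx\le2^kM.$$

*Proof.* Since $\Phi(s)+\Phi(t)-\Phi(s+t)=\Phi(s)\Phi(t)$, the integrand is at most $\sum_a\Phi(v_j(x+2^ja))-\Phi(v_{j+1}(x))$. Hence the $j$-th term is at most $2^k(I_j-I_{j+1})$, where $I_j=2^{-jk}\int\Phi(v_j)\in[0,M]$. ∎

Write $|s|_*=\operatorname{dist}(s,\mathbb Z)$. A *test pair* consists of two $k$-dimensional convex polytopes $\Delta,\Delta'$ that lie in a common $k$-plane and have disjoint relative interiors. For a scalar polyhedral current $S$,
$$\sum_j2^{-jk}\int|S\cdot(x+2^j\Delta)|_*\,|S\cdot(x+2^j\Delta')|_*\,dx\le C(\Delta,\Delta')\,\mathbf M(S).\tag{3.2}$$
To see this, translate the pair so that it lies in two adjacent $k$-cubes $\Delta_0$ and $\Delta_0+a$, where $\Delta_0$ has a vertex at the origin. Let $v_j(x)$ be the sum of the absolute multiplicities of $S$ at its intersection points with $x+2^j\Delta_0$. The area formula gives $2^{-jk}\int v_j\le\mathcal H^k(\Delta_0)\mathbf M(S)$, and Lemma 3.1 applies.

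We now define a random rounding to half-integers. Let $\lambda$ be uniform in $(1/8,1/4)$. Let $\mathcal R(s)$ be the nearest integer to $s$ if $|s|_*\le\lambda$, and $\lfloor s\rfloor+\frac12$ otherwise. Then $\mathcal R$ is odd, $\mathcal R(s+1)=\mathcal R(s)+1$, and $|\mathcal R(s)|\le C|s|$.

The *defect* of a list of at most $2^{n+1}$ numbers $s_i$ with integer sum is $\mathrm{def}=\sum_i(\mathcal R(s_i)-s_i)$. It is bounded by $C$. With $\beta=2^{-n-4}$, it vanishes if all $|s_i|_*\le\beta$. Moreover,
$$\mathbb E|\mathrm{def}|\le C|s_1+s_2|_*\qquad\text{if }|s_i|_*\le\beta\text{ for all }i\ge3.\tag{3.3}$$
Indeed, in this case $\mathrm{def}=\mathcal R(s_1)-\mathcal R(s_1+e)$ for a number $e$ independent of $\lambda$, with $|e|=|s_1+s_2|_*$. This vanishes unless a point of $\pm\lambda+\mathbb Z$ lies between $s_1$ and $s_1+e$.

**Lemma 3.2.** *Every $(k+1)$-dimensional cube $\tau$ has a finite family of test pairs with the following property. Let $S$ be a scalar polyhedral current with integer boundary, in general position. Let $b$ be the largest value of $|S\cdot\Delta|_*|S\cdot\Delta'|_*$ on the family. Then the intersection numbers of $S$ with the oriented facets of $\partial\tau$ satisfy $\mathbb E|\mathrm{def}|\le Cb$. The family moves with $\tau$ under translations and dilations.*

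*Proof.* Let $d=k+1$ and take $\tau=[-1,1]^d\subset\mathbb R^d$. Choose vectors $v_1,\dots,v_{3d-2}$, any $d$ of which are independent, with $|v_i\cdot y|<1$ on $\tau$. Choose a closed cube $\Omega$ whose interior contains each parallelepiped defined by $d$ of the inequalities $|v_i\cdot y|\le1$.

The hyperplanes $\{y_l=\pm1\}$ and $\{v_i\cdot y=\pm1\}$ cut $\Omega$ into chambers, one of which is $\tau$. Call the facets of the chambers *walls*, and let $q$ be their number. The test pairs are the pairs of distinct walls lying in one of these hyperplanes.

Consider the graph whose vertices are the chambers and the exterior of $\Omega$, and whose edges are the walls. Since $\partial S$ is integer, the fluxes $S\cdot\Delta$ satisfy Kirchhoff's law modulo $\mathbb Z$. Call a wall *strong* if $|S\cdot\Delta|_*>\beta/q$. We may assume that $b<\beta^2/q^2$, since otherwise the claim is trivial. Then each hyperplane contains at most one strong wall. If it contains one, its other walls satisfy $|S\cdot\Delta|_*\le Cb$.

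We may also assume that some facet $\Delta_1$ of $\tau$ has $|S\cdot\Delta_1|_*>\beta$. By Kirchhoff's law, every cut containing $\Delta_1$ contains another strong wall. Hence $\Delta_1$ lies on a simple cycle of strong walls. This cycle crosses no hyperplane twice, so it passes through the exterior. It therefore gives a path $\gamma$ between two points $y_\pm\in\partial\Omega$, which passes through $\tau$ by way of $\Delta_1$ and a second facet $\Delta_2$.

Each of $y_\pm$ satisfies $|v_i\cdot y|\le1$ for at most $d-1$ indices. So for at least $d$ indices both $|v_i\cdot y_+|$ and $|v_i\cdot y_-|$ exceed $1$. For these indices $v_i\cdot y_+$ and $v_i\cdot y_-$ have opposite signs, because no hyperplane is crossed twice. Thus $\gamma$ crosses both hyperplanes $\{v_i\cdot y=\pm1\}$.

Let $\Omega'$ be the intersection of the half-spaces that contain $\tau$ and are bounded by hyperplanes crossed by $\gamma$. Then $\Omega'$ is a union of chambers and lies in the interior of $\Omega$. Every chamber of $\gamma$ other than $\tau$ lies beyond the hyperplane of $\Delta_1$ or that of $\Delta_2$. Hence $\Delta_1$ and $\Delta_2$ are the only strong walls on $\partial\Omega'$, and Kirchhoff's law gives
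$$|S\cdot\Delta_1+S\cdot\Delta_2|_*\le Cb.$$

If a third facet had $|S\cdot\Delta|_*>\beta$, a simple path of strong walls would lead from $\tau$ through that facet to the exterior. It could leave $\Omega'$ only through $\Delta_1$ or $\Delta_2$, and so it would return to $\tau$, which is impossible. We conclude by (3.3). ∎

We use the following result of R. Young [16, Theorem 1.2].

> For every cellular $m$-cycle modulo $2$ in the unit grid of $\mathbb R^n$, there is an integer cellular cycle congruent to it whose mass is at most $C$ times larger.

**Proposition 3.3.** *If $\partial S$ is integer and polyhedral, there is a polyhedral $U\in\mathbf I_1$ with $\partial U=\partial S$ and $\mathbf M(U)\le C\,\mathbf M(S)$.*

*Proof.* We argue componentwise, so let $N=1$ and $T=\partial S$. Replacing $S$ by $HT+PS$ for a suitable fine grid, we may assume that $S$ is polyhedral.

Choose $j_0$ with $2^{j_0}\mathbf M(T)\le\mathbf M(S)$, and choose $j_1$ large. Let $x$ be uniform in $[0,2^{j_1})^n$. For $j_0\le j\le j_1$, let $P^j,H^j$ be the operators of the grid $x+2^j\mathbb Z^n$. These grids are nested, so $P^{j+1}P^j=P^{j+1}$. With probability at least $1/2$ the support of $S$ lies in one open cell of the coarsest grid, and then $P^{j_1}S=0$.

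Let $h_j$ be obtained by applying $\mathcal R$ to the coefficients of $P^jS$, and put
$$t_j=P^jT-\partial h_j,\qquad e_j=P^{j+1}h_j-h_{j+1}.$$
Up to sign, the coefficients of $t_j$ are the defects estimated in Lemma 3.2.

A coefficient of $e_j$ is the defect of the list formed by $-S\cdot\Delta$ and the numbers $S\cdot\Delta'$, where $\Delta'$ runs over the $2^k$ children of a $k$-cube $\Delta$. Let $b$ be the largest product $|S\cdot\Delta'|_*|S\cdot\Delta''|_*$ for two distinct children. If all children have $|S\cdot\Delta'|_*\le2^{-n}\beta$, the defect vanishes. Otherwise all children but one have $|S\cdot\Delta'|_*\le Cb$. Then $\mathbb E|\mathrm{def}|\le Cb$, by (3.3) if $b$ is small and trivially if it is not.

Averaging over $x$ and using (3.2), we obtain
$$\sum_j\mathbb E\big[2^j\mathbf M(t_j)+\mathbf M(e_j)\big]\le C\,\mathbf M(S).$$

We have $P^{j+1}t_j=t_{j+1}-\partial e_j$, and so $t_j-t_{j+1}=\partial(H^{j+1}t_j-e_j)$. The dual cells of one grid are transversal to the next grid and occupy finitely many positions relative to it. Hence $\mathbf M(H^{j+1}t_j)\le C2^j\mathbf M(t_j)$.

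We can therefore choose $x$ and $\lambda$ such that $P^{j_1}S=0$ and
$$U'=h_{j_0}+\sum_{j_0\le j<j_1}(H^{j+1}t_j-e_j)$$
satisfies $\partial U'=P^{j_0}T$ and $\mathbf M(U')+\mathbf M(H^{j_0}T)\le C\,\mathbf M(S)$.

The chain $2U'$ is integer and cellular in the grid $x+2^{j_0-1}\mathbb Z^n$, and it is a cycle modulo $2$. Let $U''$ be the integer cycle given by Young's theorem. Then $U=H^{j_0}T+U'-\frac12U''$ has the required properties. ∎

### 3.2. Optimal construction at a single scale

Let $C_1$ be $c$ times the constant of Proposition 3.3. We introduce the auxiliary functional
$$F_\sigma(X)=\inf\{E_\sigma(V)+C_1\mathbf B(X-V):\ V\in\mathbf I_\sigma\text{ polyhedral}\}.$$
It is subadditive, and $F_\sigma\le C_1\mathbf B$. Suppose that $\partial S$ is integer and polyhedral and that $\sigma=1/p$. Applying Proposition 3.3 to $p$ times a filling of $\partial S-\partial V$, we get
$$\mathcal E_\sigma(\partial S)\le\inf\{E_\sigma(U):U\in\mathbf I_\sigma\text{ polyhedral},\ \partial U=\partial S\}\le F_\sigma(S).\tag{3.4}$$

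**Lemma 3.4.** *For $\varepsilon\in(0,1)$ and $L\ge1$ there is $K$ with the following property. If $X$ is supported in a closed cube of radius $\ell$, $\mathbf M(X)\le a$ and $\ell\,\mathbf M(\partial X)\le La$, then for every $\sigma>0$*
$$F_\sigma(X)\le E_0(X)+C\varepsilon a+K\sigma\ell^m.$$

*Proof.* We may take the cube to be $\overline{Q(0,1)}$. Choose almost optimal decompositions for an $\varepsilon$-net of the unit sphere of $\mathbb R^N\otimes\Lambda_m\mathbb R^n$, and add the coordinate pairs $(\pm e_l,e_I)$. This gives finitely many pairs $(b_i,\xi_i)$, with $b_i\neq0$, such that every $\Xi$ can be written as
$$\Xi=\sum_i\lambda_i\,b_i\otimes\xi_i,\qquad\lambda_i\ge0,\qquad\sum_i\lambda_i\psi(b_i,\xi_i)\le g(\Xi)+C\varepsilon|\Xi|.$$

Mollify $X$ at scale $\varepsilon/L$, and then average over the cubes $Q$ of a grid of side $\varepsilon^2/L$. This does not increase $E_0$, and it changes $X$ by at most $C\varepsilon a$ in $\mathbf B$. The result has the form $\sum_{Q,i}\lambda_{Q,i}\,b_i\otimes\xi_i\,1_Q\,dx$, where $Q$ runs over a fixed finite family and
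$$\sum_{Q,i}\lambda_{Q,i}|Q|\,\psi(b_i,\xi_i)\le E_0(X)+C\varepsilon a.$$

For each pair $(Q,i)$, fill most of $Q$ by finitely many disjoint boxes $\Delta\times\Delta'$, where $\Delta$ is an $m$-cube oriented by $\xi_i$. Replace each box by copies of $\Delta$ placed at the points of a fine grid in $\Delta'$, with equal weights of sum $\mathcal H^k(\Delta')$. Moving a copy of $\Delta$ by a distance $h$ changes it by at most $h\,\mathcal H^{m-1}(\partial\Delta)$ in $\mathbf B$. So we can approximate $b_i\otimes\xi_i\,1_Q\,dx$ within $\varepsilon|Q|$ in $\mathbf B$.

We have found finitely many currents $D_h$, independent of $X$, each an $m$-cube with a multiplicity $b_i$, and weights $w_h\ge0$ such that
$$\mathbf B\Big(X-\sum_hw_hD_h\Big)\le C\varepsilon a,\qquad\sum_hw_hE_1(D_h)\le E_0(X)+C\varepsilon a.$$
Round each $w_h$ down to a multiple of $\sigma$. This changes the sum by at most $K\sigma$ in mass. By subadditivity, the rounded sum has $E_\sigma$-energy at most $\sum_hw_hE_1(D_h)$. ∎

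Let $\Sigma$ be a finite union of $m$-polytopes, and let $X=\theta\otimes\xi\,\mathcal H^m\llcorner\Sigma$ with $\theta$ integrable. Approximate $X$ in mass by a sum of disjoint $m$-cubes in $\Sigma$ with constant multiplicities, and apply the lemma to each cube. We get
$$F_\sigma(X)\le E_0(X)+C\varepsilon\,\mathbf M(X)+K\sigma\,\mathcal H^m(\Sigma).\tag{3.5}$$

## 4. Approximation of cycles

In this section $\varepsilon\in(0,1/10)$ is fixed, $Y$ is a cycle, and $\mu\ge\|Y\|$ is a finite measure with compact support. We write
$$D(x,r)=r^{-m}\mu(Q(x,r)).$$

### 4.1. Cancellation and density

The cube $Q(x,r)$ is *doubling* if $\mu(Q(x,4r))\le2\cdot9^n\mu(Q(x,r))$. It is *balanced* if it is doubling and
$$\int_{Q(x,2r)}|Y*\varphi_{\varepsilon r}|\,dy\le\varepsilon\,\mu(Q(x,r)).$$
A balanced cube can be cut out at a small cost.

**Lemma 4.1.** *If $Q(x,r)$ is balanced, there is $t\in(r,2r)$ such that the cube $Q'=Q(x,t)$ and its shell $\mathcal S=\{y:\big||y-x|_\infty-t\big|\le2\varepsilon r\}$ satisfy*
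$$\mu(\mathcal S)+\mathbf B(Y\llcorner Q')\le C\varepsilon\,\mu(Q(x,r)).$$

*Proof.* Averaging in $t$ gives the bound on $\mu(\mathcal S)$. Then apply (2.2) with $s=\varepsilon r$ and a cutoff $w$ between $Q(x,t-\varepsilon r)$ and $Q'$. ∎

Fix a dyadic number $r_0$ and a threshold $\delta>0$. For $R\in[r_0,\infty]$ consider the following condition.

> $(\mathrm H_R)$ No cube $Q(x,r)$ with dyadic $r\in[r_0,R)$ and $D(x,r)\ge\delta$ is balanced.

Under this condition, the density can rarely increase much as the scale decreases. Let $D^*_s(y)$ be the maximum of $D(y,r)$ over dyadic $r\in[r_0,s]$.

**Lemma 4.2.** *There is $\Theta=\Theta(\varepsilon)\ge1$, independent of $\delta$, such that $(\mathrm H_R)$ implies the following.*

*(i) If $s\in[r_0,R]$ is dyadic, $\lambda\ge\delta$ and $\mu(Q(x,4s))\le\lambda s^m$, then*
$$\mu\{y\in Q(x,s):D_s^*(y)>\Theta\lambda\}\le\varepsilon\lambda s^m.$$

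*(ii) Suppose that $\delta=\varepsilon^{m+2}/(2\cdot32^m\Theta)$. Let $\mathcal U$ be the set of points $x$ such that $D(x,r_0)\ge\varepsilon^{m+2}$ and $D(x,s)<2^m\delta$ for some $s\in[r_0,R]$. Then every Borel set $G$ satisfies*
$$\mu(\mathcal U\cap G)\le C\varepsilon\,\mu(G+Q(0,R)).$$

*Proof.* (i) For $t\ge16^m\lambda$, let $\Omega_t=\{y\in Q(x,s):D^*_s(y)>t\}$. Given $y\in\Omega_t$, let $r=r(y)$ be the largest dyadic radius in $[r_0,s]$ with $D(y,r)>t$. Then $r<s/16$ and $D(y,4r)\le t$. So $Q(y,r)$ is doubling, and by $(\mathrm H_R)$ it is not balanced.

Let $\Theta_1\ge4^m$, and let $J=\{z\in Q(y,3r):D_s^*(z)>\Theta_1t\}$. For $z\in Q(y,3r)$ and dyadic $r'\in[r,s]$ we have $D(z,r')\le4^mt$. Hence each point of $J$ is the centre of a cube in $Q(y,4r)$ with density larger than $\Theta_1t$. By Besicovitch's theorem, the projection $\pi_I(J)$ on each coordinate $m$-plane has measure at most $Cr^m/\Theta_1$.

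Let $f=h*\varphi_{\varepsilon r}$, where $|h|\le1$ and $h$ vanishes outside $Q(y,2r)$. The current $(\pi_I)_\#(fY)$ is normal and top-dimensional. It is therefore given by a function $u\in BV(\mathbb R^m;\mathbb R^N)$, and $|Du|(\mathbb R^m)\le C(\varepsilon r)^{-1}\mu(Q(y,r))$. Split $\int u$ over $\pi_I(J)$ and its complement. The Sobolev inequality gives
$$\Big|\int f\,dY_I\Big|\le C|\pi_I(J)|^{1/m}|Du|(\mathbb R^m)+\mu(Q(y,3r)\setminus J).$$
Taking the supremum over $h$ and summing over the components, we obtain
$$\varepsilon\mu(Q(y,r))\le C\varepsilon^{-1}\Theta_1^{-1/m}\mu(Q(y,r))+C\mu(Q(y,3r)\setminus J).$$
We fix $\Theta_1=\Theta_1(\varepsilon)$ so large that the first term on the right can be absorbed.

Every $z\in Q(y,3r)$ has $D^*_s(z)\ge D(z,4r)>4^{-m}t$. Applying Besicovitch's theorem to the cubes $Q(y,3r(y))$ gives
$$\mu(\Omega_t)\le C\varepsilon^{-1}\mu\{z\in Q(x,2s):4^{-m}t<D_s^*(z)\le\Theta_1t\}.$$
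For $t_i=16^m\lambda(4^m\Theta_1)^i$ the sets on the right are disjoint, while the sets $\Omega_{t_i}$ decrease. Hence $i\,\mu(\Omega_{t_i})\le C\varepsilon^{-1}\lambda s^m$. It suffices to take $i\ge C\varepsilon^{-2}$.

(ii) Let $x\in\mathcal U$, with $s$ as in the definition. The choice of $\delta$ forces $s\ge4r_0$. Let $s(x)\ge r_0$ be the largest dyadic radius not exceeding $s/4$ with $D(x,s(x))\ge\delta$. Then
$$\mu(Q(x,4s(x)))\le32^m\delta\,s(x)^m.$$
This follows from maximality if $16s(x)\le s$, and from $D(x,s)<2^m\delta$ otherwise. By (i) with $\lambda=32^m\delta$,
$$\mu(\mathcal U\cap Q(x,s(x)))\le C\varepsilon\,\mu(Q(x,s(x))).$$
Besicovitch's theorem concludes the proof. ∎

From now on $\delta$ has the value given in (ii).

### 4.2. Flatness at most scales

We say that $Y$ is *$\gamma$-flat at $(z,\ell)$* if there are an oriented affine $m$-plane $\Pi$ and a vector $\theta\in\mathbb R^N$ such that
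$$\big|(Y-\theta\otimes[\![\Pi]\!])(\omega)\big|\le\gamma\ell^m$$
for all $m$-forms $\omega$ supported in $Q(z,\ell/\gamma)$ with $|\omega|\le1$ and $\operatorname{Lip}\omega\le1/\ell$. The value $\theta=0$ is allowed.

**Lemma 4.3.** *For $\gamma,\Lambda>0$ there is $K$ with the following property. Given $Q(x_0,R)$, consider the pairs $(z,\ell)$ with dyadic $\ell\le R/K$ and $z\in\ell\mathbb Z^n\cap Q(x_0,3R)$ such that*
$$\mu(Q(z,s))\le\Lambda s^m\quad\text{for }\ell\le s\le R.$$
*Those pairs at which $Y$ is not $\gamma$-flat satisfy $\sum\ell^m\le K\mu(Q(x_0,4R))$.*

*Proof.* For a normal current $X$, let $U_j(y)=X(y+[0,2^j)^n)$. Let $u_j^I(y)$ be the flux of $X$ through the $k$-cube $y+[0,2^j)^{I^c}$. That is, $u^I_j$ is the convolution of $X_I$ with $\mathcal H^k$ restricted to $-[0,2^j)^{I^c}$.

Each $u_j^I$ is a $BV$ function. Its derivatives in the directions of $I^c$ are measures, since they can be placed on the kernel. For $i\in I$,
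$$\partial_iX_I=\pm(\partial X)_{I\setminus\{i\}}+\sum_{l\in I^c}\pm\,\partial_lX_{(I\setminus\{i\})\cup\{l\}},$$
so the remaining derivatives are measures too. For $j$ fixed, the local $BV$ norm is controlled by the local masses of $X$ and $\partial X$.

Define
$$\begin{aligned}d_j(y)={}&2^{-jn}\Big(\sum_{a\in\{0,1\}^n}|U_j(y+2^ja)|-|U_{j+1}(y)|\Big)\\&+2^{-jk}\sum_I\ \max_{a\ne a'\in\{0,1\}^{I^c}}\Phi\big(|u^I_j(y+2^ja)|\big)\,\Phi\big(|u_j^I(y+2^ja')|\big).\end{aligned}$$
Both terms are nonnegative. The integrals of the first telescope, and Lemma 3.1 applies to the second. Hence
$$\sum_j\int d_j\,dy\le C\,\mathbf M(X).\tag{4.1}$$

We claim that there is $J=J(\gamma,\Lambda)$ such that a cycle is $\gamma$-flat at $(z,\ell)$ whenever it satisfies the density bound for $\ell\le s\le8J\ell$ and
$$\sum_{\ell/J\le2^j\le J\ell}\ \int_{Q(z,J\ell)}d_j\,dy\le\ell^m/J.$$

If not, rescale a sequence of counterexamples, with $J\to\infty$, to $(z,\ell)=(0,1)$. A subsequence converges locally weakly$*$ to a current $Y_\infty$ with locally finite mass and no boundary. The functions $U_j$ converge almost everywhere, and the $u_j^I$ converge in $L^1_{\rm loc}$ by compactness in $BV$. Thus all the functions $d_j$ of $Y_\infty$ vanish almost everywhere.

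Iterating the vanishing of the first term shows that $|Y_\infty(Q)|=\|Y_\infty\|(Q)$ for almost every cube $Q=y+[0,2^j)^n$. Hence $Y_\infty=\Xi\,\nu$ for a constant $\Xi\ne0$ and a measure $\nu\ge0$. Suppose that $\nu\ne0$, and choose $I$ with $\Xi_I\ne0$.

Let $L$ be the smallest subspace with $\Xi\in\mathbb R^N\otimes\Lambda_mL$. It is spanned by the contractions of the components of $\Xi$ with $(m-1)$-covectors. So $\partial Y_\infty=0$ says that $\nu$ is invariant under translations in $L$. Since $\Xi_I\ne0$, the space $L$ contains an $m$-plane $L_0$ that is a graph over $\mathbb R^I$. Therefore
$$\nu=\int\mathcal H^m\llcorner(y+L_0)\,d\nu_0(y)$$
for a measure $\nu_0$ on $\mathbb R^{I^c}$.

Up to a positive factor, $|u_j^I|$ is the $\nu_0$-measure of a translated cube of side $2^j$. The vanishing of the second term of $d_j$ forces $\operatorname{spt}\nu_0$ to be a single point. Invariance then gives $L=L_0$.

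In all cases $Y_\infty=\theta\otimes[\![\Pi]\!]$. The test forms in the definition of flatness are precompact in the uniform norm, so we have a contradiction. This proves the claim.

Now apply (4.1) to $X=wY$, where $w$ is a cutoff between $Q(x_0,7R/2)$ and $Q(x_0,4R)$. If $\ell\le R/(8J)$, the integrals in the claim are the same for $X$ and for $Y$. Each pair $(y,j)$ occurs in a number of these integrals that is bounded in terms of $J$. The lemma follows. ∎

### 4.3. Optimal construction in a cube

The next result is the main step of the proof. It quantizes $Y$ in a cube at almost no cost, except on a part $\chi Y$ that is confined to a set of bounded size.

**Proposition 4.4.** *For $\Lambda_1>0$ there are $K,\sigma_0>0$, depending on $\varepsilon$ and $\Lambda_1$, with the following property. Let $R\ge r_0$ be dyadic. Assume that $(\mathrm H_R)$ holds, that $Q(x_0,R)$ is balanced, and that $\delta\le D(x_0,R)\le\Lambda_1$. Let $Q'$ be given by Lemma 4.1, and set $a=\mu(Q(x_0,R))$. Then there is a Borel function $\chi:Q'\to[0,1]$ such that:*

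*(i) $F_\sigma((1-\chi)Y\llcorner Q')\le E_0((1-\chi)Y\llcorner Q')+C\varepsilon a$ for all $\sigma\le\sigma_0$;*

*(ii) $\mu\{x\in Q':\chi(x)<1,\ D(x,r_0)\ge\varepsilon^{m+2}\}\le C\varepsilon a$;*

*(iii) $\{\chi>0\}$ is covered by cubes of radii $r_h\le Kr_0$ with $\sum_hr_h^m\le Ka$.*

*Proof.* *Step 1. The function $\chi$ and the blocks.*

Put $\Lambda_2=C\Theta\Lambda_1$. Let $\kappa$ be a dyadic number with $\log\kappa\ge1/\varepsilon$. Let $K_1$ be a large dyadic number, depending only on $\Lambda_2$, $\kappa$ and $\delta$, to be fixed in Step 2. Set $\rho_j=K_1r_0\kappa^j$, and let $j^*$ be the largest integer with $\rho_{j^*+2}\le\varepsilon R$.

If $j^*\le0$, take $\chi=1$. Then $R\le Kr_0$ and $R^m\le a/\delta$, so there is nothing more to prove. We assume from now on that $j^*\ge1$.

Apply Lemma 4.2(i), with $s=R/2$ and $\lambda=CD(x_0,R)$, to boundedly many cubes covering $Q'$. This shows that
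$$G=\{y\in Q':D^*_{R/2}(y)>\Lambda_2\}\quad\text{satisfies}\quad\mu(G)\le C\varepsilon a.$$

Define the Lipschitz function
$$\rho(x)=\sup\Big(\{\rho_0\}\cup\{r-2|x-y|_\infty:\ y\in\mathbb R^n,\ 0<r\le R,\ D(y,r)<\delta\}\Big).$$
By definition,
$$D(x,s)\ge\delta\qquad\text{for }\rho(x)<s\le R.\tag{4.2}$$
If $\rho(x)>\rho_0$, then $D(x,r/2)<2^m\delta$ for some $r\in(\rho_0,R]$.

Let $\alpha_0,\dots,\alpha_{j^*}$ be the partition of unity on $[\rho_0,\infty)$ that is piecewise affine in the logarithm of the variable, satisfies $\alpha_j(\rho_j)=1$, and is constant beyond $\rho_{j^*}$. Set $\chi=\alpha_0(\rho)$.

Property (ii) follows from Lemma 4.2(ii). If $\chi(x)>0$, then $D(x,\rho_1)\ge\delta$ by (4.2). So (iii) follows from Besicovitch's theorem.

A *block* is a pair $B=(j,z)$ with $1\le j\le j^*$ and $z\in\ell\mathbb Z^n$, where $\ell=\ell_B=\rho_{j+2}$. Let $w_B$ be the product of $\alpha_j(\rho)$ with the standard tent function centred at $z$ and supported in $\overline{Q(z,\ell)}$. Then $\sum_Bw_B=1-\alpha_0(\rho)$, and the supports $O_B=\operatorname{spt}w_B$ have bounded overlap. Put
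$$X_B=w_BY,\qquad a_B=\mu(O_B).$$

We retain only the blocks with $O_B\subset Q'$, $O_B\not\subset G$ and $a_B>0$. Within $Q'$, the other blocks are carried by $G$ and by the shell of $Q'$, up to a null set. Since $\sum_Ba_B\le Ca$ for the retained blocks, it suffices to prove that
$$F_\sigma\Big(\sum_BX_B\Big)\le\sum_BE_0(X_B)+C\varepsilon a,\tag{4.3}$$
where all sums now run over the retained blocks.

Each retained block contains a point of $Q'\setminus G$. Together with the density bound on $Q(x_0,4R)$, this gives
$$\mu(Q(z,s))\le C\Lambda_2s^m\qquad\text{for }\ell\le s\le R.\tag{4.4}$$
On $O_B$ we have $\rho\ge\ell\kappa^{-3}$, and also $\rho\le\ell/\kappa$ if $j<j^*$. Since $Y$ is a cycle and $|\nabla w_B|\le C\varepsilon/\rho+C/\ell$,
$$\ell\,\mathbf M(\partial X_B)\le C\kappa^3a_B,\qquad\qquad\|\partial X_B\|\le\frac{C\varepsilon}{\rho}\,\mu\llcorner O_B\quad\text{if }j<j^*.\tag{4.5}$$

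*Step 2. Replacing a flat block by a change of multiplicity.*

Let $0<\gamma\le\varepsilon/\kappa$. Call $B$ *good* if $\ell\le\gamma R$ and $Y$ is $\gamma$-flat at $(z,\ell)$. In that case $j<j^*$.

We claim that, if $\gamma$ is small enough, every good block admits an index $l=l(B)$ and a Lipschitz map $f_B:\mathbb R^n\to\mathbb R^N$, supported in $Q(z,C\ell)$, with
$$|f_B|\le Ka_B\ell^{-m},\qquad\mathbf B(X_B-f_B\otimes Y^l)\le C\varepsilon a_B.\tag{4.6}$$
In this step the constants $K$ do not depend on $\gamma$.

Rescale space so that $\ell=1$. Let $\theta$ and $\Pi$ be as in the definition of flatness, and put $V=Y-\theta\otimes[\![\Pi]\!]$. By duality,
$$\int_{Q(z,1/(2\gamma))}|V*\varphi_s|\,dy\le C\gamma/s\qquad\text{for }0<s\le1.\tag{4.7}$$

Fix $x\in O_B$ and a dyadic $s\in(\rho(x),2\rho(x)]$. By (4.2), $\mu(Q(x,s))\ge\delta s^m\ge\delta\kappa^{-3m}$.

If $Q(x,s)$ is not doubling, some cube of radius $s/2$ centred in $Q(x,4s)$ has at least twice its measure. Repeat this selection until a doubling cube appears. All selected cubes lie in $Q(x,9s)\subset Q(z,2)$. By (4.4), the process stops after at most $\log_2(C\Lambda_2\kappa^{3m}/\delta)$ steps. With $K_1\ge C\Lambda_2\kappa^{3m+3}/\delta$, it produces a doubling cube $Q(y,s')$ with
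$$|y-x|_\infty\le8s,\qquad 1/K_1\le s'\le s,\qquad\mu(Q(y,s'))\ge\delta s^m.$$

Since $\ell\ge K_1r_0$, the radius of this cube before rescaling is at least $r_0$. By $(\mathrm H_R)$ the cube is not balanced, so
$$\int_{Q(y,2s')}|Y*\varphi_{\varepsilon s'}|\ge\varepsilon\delta\kappa^{-3m}.$$
For small $\gamma$, (4.7) gives half of this lower bound with $\theta\otimes[\![\Pi]\!]$ in place of $Y$. Thus $\Pi$ meets $Q(y,3s')$, and $|\theta|\ge1/K$. Flatness and (4.4) also give $|\theta|\le K$. In particular,
$$\operatorname{dist}(x,\Pi)\le C\rho(x)\qquad\text{for all }x\in O_B.$$

Let $\pi$ be the orthogonal projection onto $\Pi$. The homotopy formula and (4.5) give
$$\mathbf B(X_B-\pi_\#X_B)\le C\int\operatorname{dist}(\cdot,\Pi)\,d\|\partial X_B\|\le C\varepsilon a_B.$$
We have $\pi_\#X_B=u\otimes[\![\Pi]\!]$, where $\|u\|_{L^1}\le Ca_B$ and $|Du|(\Pi)\le C\varepsilon\kappa^3a_B$. Let $\tilde u$ be the mollification of $u$ in $\Pi$ at scale $\kappa^{-3}$. Then
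$$\|u-\tilde u\|_{L^1}\le C\varepsilon a_B,\qquad|\tilde u|+|\nabla\tilde u|\le Ka_B.$$

Choose $l$ with $|\theta_l|\ge|\theta|/\sqrt N$. Let $f_B$ be $\theta_l^{-1}\,\tilde u\circ\pi$, multiplied by a cutoff that equals $1$ on $\operatorname{spt}\tilde u$ and is supported in $Q(z,C)$. Then
$$f_B\otimes Y^l-\tilde u\otimes[\![\Pi]\!]=f_B\otimes V^l.$$
By (2.2) with $s=\sqrt\gamma$, together with (4.4) and (4.7), we have $\mathbf B(f_B\otimes V^l)\le K\sqrt\gamma\,a_B$. This proves (4.6) for small $\gamma$, which we now fix.

Lemma 4.3 controls the blocks with $\ell\le R/K$ that are not good. There are at most $K$ larger blocks, and $R^m\le a/\delta$. Hence
$$\sum_{B\text{ not good}}\ell_B^m\le Ka.\tag{4.8}$$

*Step 3. Sampling.*

Let $\eta>0$; the constants $K$ below do not depend on it. Put
$$p_B=\min\{1,\ a_B/(\eta\ell_B^m)\}\quad\text{if }B\text{ is good},\qquad p_B=1\quad\text{otherwise}.$$
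Let $\zeta_B$ be independent random variables, equal to $1/p_B$ with probability $p_B$ and to $0$ otherwise. Then $\mathbb E\zeta_B=1$, $\mathbb E|\zeta_B-1|\le2$ and $\operatorname{Var}\zeta_B\le1/p_B$. By (4.6),
$$\mathbb E\,\mathbf B\Big(\sum_B(\zeta_B-1)X_B\Big)\le C\varepsilon a+\sum_{l=1}^N\mathbb E\int\Big|\sum_{p_B<1,\ l(B)=l}(\zeta_B-1)f_B\Big|\,d\mu.$$

All the maps $f_B$ are supported in $Q(x_0,4R)$. By (4.4) and (4.6), $\int|f_B|^2d\mu\le Ka_B^2\ell_B^{-m}$. The Cauchy–Schwarz inequality and independence bound the last term by
$$Ca^{1/2}\Big(\sum_{p_B<1}\frac{\eta\ell_B^m}{a_B}\cdot\frac{Ka_B^2}{\ell_B^m}\Big)^{1/2}\le K\sqrt\eta\;a.$$
Fix $\eta$ so that this is at most $\varepsilon a$.

Finally, apply Lemma 3.4 to each nonzero current $\zeta_BX_B$, with $\zeta_Ba_B$ in place of $a$ and with $L=C\kappa^3$. This is allowed by (4.5). Subadditivity gives
$$F_\sigma\Big(\sum_BX_B\Big)\le\sum_B\mathbb E\,F_\sigma(\zeta_BX_B)+C\varepsilon a\le\sum_BE_0(X_B)+C\varepsilon a+K\sigma\sum_Bp_B\ell_B^m.$$
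By (4.8), the last sum is at most $Ka+Ca/\eta$. This proves (4.3) for all $\sigma$ below a threshold $\sigma_0(\varepsilon,\Lambda_1)$. ∎

## 5. The upper bound

We will use the following cutting procedure twice. Start from a current $X_0=X$ and the measure $\mu_0=\|X\|$. At step $i$, choose a cube $Q_i$ and a current $W_i$ with $\mathbf M(W_i)\le C\varepsilon\mu_i(Q_i)$, and set
$$X_{i+1}=X_i\llcorner Q_i^c+W_i,\qquad\mu_{i+1}=\mu_i\llcorner Q_i^c+\|W_i\|.$$
At the last step, $Q_i=\mathbb R^n$ and $W_i=0$. We take $\varepsilon$ so small that each step lowers the total mass of $\mu_i$ by at least $\mu_i(Q_i)/2$.

Let $G_i$ be the complement of the cubes preceding $Q_i$, and let $\Omega_i=Q_i\cap G_i$. The sets $\Omega_i$ partition $\mathbb R^n$. We have $\mu_i\ge\|X_i\|$ and $\mu_i\ge\|X\|\llcorner G_i$. Moreover,
$$\sum_i\mu_i(Q_i)\le2\mathbf M(X),\qquad X_i\llcorner Q_i=X\llcorner\Omega_i+J_i,\qquad\sum_i\mathbf M(J_i)\le\sum_i\mathbf M(W_i)\le C\varepsilon\mathbf M(X).\tag{5.1}$$
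For the bound on the $J_i$, note that at step $i$ the current $X_i-X\llcorner G_i$ loses its part $J_i$ in $Q_i$ and gains $W_i$.

We first treat currents whose diffuse part has bounded density.

**Proposition 5.1.** *For small $\varepsilon>0$ and any $\Lambda\ge1$ there is $\sigma_0>0$ with the following property. Let $S$ be polyhedral with integer boundary, and let $\Sigma_0$ be a finite union of $m$-polytopes. Suppose that*
$$\|S\|\llcorner\Sigma_0^c\le\nu+\nu',\qquad\nu(Q(x,r))\le\Lambda r^m\quad\text{for all }x,r,$$
*where $\nu$ and $\nu'$ are measures. Put $M=\mathbf M(S)+\mathcal H^m(\Sigma_0)$. Then, for $\sigma\le\sigma_0$,*
$$F_\sigma(S)\le E_0(S)+C\varepsilon M+C\nu'(\mathbb R^n).$$

*Proof.* *Step 1. Reduction to a cycle.*

Let $U$ be given by Proposition 3.3, and put
$$Z=S-U,\qquad A=\operatorname{spt}U\cup\Sigma_0.$$
Then $Z$ is a polyhedral cycle, $Z=S$ outside $A$, and $\mathbf M(Z)+\mathcal H^m(A)\le CM$. Decompose $Z$ into faces that meet in $\mathcal H^m$-null sets, so that each face lies in $A$ or meets $A$ in a null set.

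Set $\Lambda_1=2^m\Lambda/\varepsilon$, and let $K_*\ge1$ be the constant of Proposition 4.4. Let $\Sigma$ be the union of $A$ and of the faces on which the multiplicity of $Z$ has norm at least $\varepsilon/K_*$. Then $\mathcal H^m(\Sigma)\le KM$.

Let $\mathcal N$ be the set of points $x$ of a face for which $Q(x,2K_*r_0)$ meets another face or the relative boundary of that face. Choose a dyadic $r_0$ so small that $\|Z\|(\mathcal N)\le\varepsilon M$.

*Step 2. Cutting out balanced cubes.*

Run the cutting procedure from $X=Z$, and write $Y_i$ for $X_i$. At step $i$, consider the cubes with dyadic radius at least $r_0$ that are balanced for $(Y_i,\mu_i)$ and have density at least $\delta$.

If there are any, choose one of smallest radius $R_i$, and call its measure $a_i$. Lemma 4.1 provides $Q_i$ and $W_i$ with $\partial W_i=\partial(Y_i\llcorner Q_i)$. Then $Y_{i+1}$ is a cycle. Each step removes mass at least $\delta r_0^m/2$, so the procedure ends. Condition $(\mathrm H_{R_i})$ holds at step $i$, and $(\mathrm H_\infty)$ holds at the last step.

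Define $\chi_i$ on $Q_i$ as follows.

- If $a_i\le\Lambda_1R_i^m$, use the function given by Proposition 4.4.
- If $a_i>\Lambda_1R_i^m$, put $\chi_i=1$.
- At the last step, put $\chi_i=0$.

At the last step $F_\sigma(Y_i)=0$, because $Y_i$ is a cycle. Let $\chi=\chi_i$ on $\Omega_i$. Proposition 4.4(i) and (5.1) give, for small $\sigma$,
$$F_\sigma((1-\chi)Z)\le E_0((1-\chi)Z)+C\varepsilon M.\tag{5.2}$$

*Step 3. Location of the remaining part.*

We claim that
$$\int_A(1-\chi)\,d\|Z\|\le C\varepsilon M,\qquad\int_{\Sigma^c}\chi\,d\|Z\|\le C\varepsilon M+\nu'(\mathbb R^n).\tag{5.3}$$

For the first bound we may discard three sets, each of $\|Z\|$-measure at most $C\varepilon M$. They are $\mathcal N$, the part of $A$ where the multiplicity of $Z$ has norm less than $\varepsilon$, and the union over $i$ of the parts of $G_i$ lying in the shell of $Q_i$.

If $x\in A\cap\Omega_i$ is a remaining point, then $Q(x,\varepsilon r_0)\subset G_i$. Therefore, for small $\varepsilon$,
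$$\mu_i(Q(x,r_0))\ge\|Z\|(Q(x,\varepsilon r_0))\ge\varepsilon^{m+2}r_0^m.$$
By Proposition 4.4(ii), the points of this kind with $\chi_i<1$ have measure at most $C\varepsilon a_i$. At the last step we use Lemma 4.2(ii) with $R=\infty$ instead, since all densities tend to $0$ at large scales. Summing by (5.1) proves the first bound.

For the second bound, suppose first that $a_i>\Lambda_1R_i^m$. Then
$$\|Z\|(\Omega_i\setminus A)\le\Lambda(2R_i)^m+\nu'(\Omega_i)\le\varepsilon a_i+\nu'(\Omega_i).$$
Otherwise use the cubes of Proposition 4.4(iii). The part of each of them outside $\Sigma\cup\mathcal N$ has $\|Z\|$-measure at most $C(\varepsilon/K_*)r_h^m$. Their total contribution is at most $C\varepsilon a_i$. Summing over $i$ proves (5.3).

*Step 4. Conclusion.*

Write $S=(U+\chi Z)+(1-\chi)Z$. Apply (3.5) to the restriction of $U+\chi Z$ to $\Sigma$, and estimate the rest by its mass. By (5.3), for small $\sigma$,
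$$F_\sigma(U+\chi Z)\le E_0(U+\chi Z)+C\varepsilon M+C\nu'(\mathbb R^n).$$

Outside $A$, the two summands of $S$ are $\chi S$ and $(1-\chi)S$, so their energies add up to that of $S$. On $A$, the summand $(1-\chi)Z$ has mass at most $C\varepsilon M$. Hence
$$E_0(U+\chi Z)+E_0((1-\chi)Z)\le E_0(S)+C\varepsilon M.$$
Together with (5.2), this proves the proposition. ∎

*Proof of Theorem 2.1.* Let $T\in\partial\mathbf I_1$ and $\partial S=T$. Since $\mathbf M(S)\le cE_0(S)$, it suffices to show, for small $\varepsilon$, that
$$\mathcal E_\sigma(T)\le E_0(S)+C\varepsilon\,\mathbf M(S)\tag{5.4}$$
for all $\sigma=1/p$ below a threshold independent of $S$ and $T$.

*Step 1. Reduction to polyhedral currents.*

By (3.1), $T=PT+\partial HT$, where $HT\in\mathbf I_1$ has arbitrarily small mass. Replacing $(T,S)$ by $(PT,S-HT)$ changes both sides of (5.4) by at most $C\mathbf M(HT)$. So we may assume that $T$ is polyhedral.

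Apply Lemma 3.4 to $S$ itself, with an arbitrarily small error and a sufficiently fine lattice. By (3.4) and $E_0\le E_\sigma$, there are polyhedral currents with boundary $T$ whose energy $E_0$ exceeds $E_0(S)$ by arbitrarily little. Their masses are then at most $C\mathbf M(S)$. So we may assume that $S$ is polyhedral too.

*Step 2. Reduction to bounded density.*

Decompose $S$ into faces with disjoint relative interiors. Let $\Sigma_0$ be the union of those on which the multiplicity has norm greater than $1$. Then $\mathcal H^m(\Sigma_0)\le\mathbf M(S)$.

Let $\nu$ be the restriction of $\|S\|$ to a compact set of points that lie in the relative interior of exactly one of the remaining faces. We choose this set so that $\nu'=\|S\|\llcorner\Sigma_0^c-\nu$ has mass at most $\varepsilon\mathbf M(S)$. There is a dyadic $r_1$ such that $\nu(Q(x,r))\le Cr^m$ for all $x$ and all $r\le r_1$.

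Put $\Lambda=\varepsilon^{-k-1}$, and run the cutting procedure from $X=S$. We keep $X_i$ polyhedral with integer boundary.

Suppose that some cube of dyadic radius $r\ge r_1$ satisfies $\mu_i(Q(x,r))\ge\Lambda r^m$. Take the smallest such $r$. Among the cubes of that radius satisfying the inequality, choose one whose measure is at least half the supremum. Then $\mu_i(Q(x,2r))\le C\mu_i(Q(x,r))$.

Choose a generic $Q_i=Q(x,t)$, with $r<t<2r$, such that the slice
$$\Gamma_i=\partial(X_i\llcorner Q_i)-(\partial X_i)\llcorner Q_i$$
has mass at most $C\mu_i(Q_i)/r$. Take a generic grid of side $\varepsilon r$ for which $\mathbf M(H\Gamma_i)\le C\varepsilon\mu_i(Q_i)$. Let $W_i'$ be obtained from $P(X_i\llcorner Q_i)$ by replacing each coefficient by its fractional part. Then
$$\mathbf M(W_i')\le C\varepsilon^{-k}r^m\le C\varepsilon\mu_i(Q_i).$$

Set $W_i=H\Gamma_i+W_i'$. By (3.1),
$$\partial(X_i\llcorner Q_i)=\partial P(X_i\llcorner Q_i)+\partial H\partial(X_i\llcorner Q_i).$$
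Modulo integer currents, the right-hand side equals $\partial W_i$. Hence both $S_i=X_i\llcorner Q_i-W_i$ and $X_{i+1}$ have integer boundary.

Each step removes mass at least $\Lambda r_1^m/2$, so the procedure ends. At the last step put $S_i=X_i$. Then $S=\sum_iS_i$, and by (5.1),
$$\sum_i\mathbf M(S_i-S\llcorner\Omega_i)\le C\varepsilon\mathbf M(S).\tag{5.5}$$

Moreover,
$$\nu(\Omega_i\cap Q(y,s))\le C\Lambda s^m\qquad\text{for all }y,s.$$
For dyadic $s<r_1$, this follows from the choice of $r_1$. For dyadic $s\in[r_1,r)$, it follows from the minimality of $r$, where $r=\infty$ at the last step. For $s\ge r$, cover $Q_i$ by boundedly many cubes of radius $r/2$.

*Step 3. Conclusion.*

Apply Proposition 5.1 to each $S_i$, with $C\Lambda$ in place of $\Lambda$. Use the set $\Sigma_0\cap\Omega_i$, which is a finite union of polytopes up to a null set, and the measures
$$\nu\llcorner\Omega_i\qquad\text{and}\qquad\nu'\llcorner\Omega_i+\|S_i-S\llcorner\Omega_i\|.$$
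The resulting threshold $\sigma_0$ depends only on $\varepsilon$, $n$, $N$ and $\psi$. For $\sigma=1/p\le\sigma_0$, (3.4), subadditivity and (5.5) give
$$\mathcal E_\sigma(T)\le\sum_iF_\sigma(S_i)\le\sum_iE_0(S_i)+C\varepsilon\mathbf M(S)\le E_0(S)+C\varepsilon\mathbf M(S).$$
This is (5.4). ∎
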